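\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\Tr}{\mathsf{Tr}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
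\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bT}{\mathbf{T}}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Residues and dihedral weight one forms]{Residues and derived Hecke operators\\ on dihedral weight one forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Darmon, Harris, Rotger and Venkatesh which expresses derived Hecke operators on dihedral weight one forms through Stark units. The pairing with the Shimura class is computed directly, as a sum of residues on $X_1(N)$. Neither the Eisenstein ideal nor special values of automorphic $L$-functions are used. For real quadratic fields the proof needs no hypothesis on ramification.
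\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A newform of weight one contributes to both $H^0$ and $H^1$ of the Hodge bundle on a modular curve. Harris and Venkatesh \cite{HV} studied derived Hecke operators, with torsion coefficients, which carry the first group to the second. They predicted that the effect of all these operators is measured by the discrete logarithms of a single Stark unit. Darmon, Harris, Rotger and Venkatesh \cite{DHRV} proved this for a class of dihedral forms. This paper gives a shorter and more elementary proof of their theorem.

\subsection{The Shimura class}
Let $N,p\geq 5$ be primes with $p\mid N-1$, let $p^t$ be the exact power of $p$ in $N-1$, and choose a surjective homomorphism
$$\log:(\Z/N\Z)^\times\longrightarrow \Z/p^t\Z.$$
The quotient $X'$ of $X_1(N)$ by the diamond operators $\langle a\rangle$ with $\log a=0$ is an \'etale cover of $X_0(N)$ over $\Z[1/6N]$, with group $\Z/p^t\Z$ \cite[\S 3.1]{HV}. The \emph{Shimura class}
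$$\fS\in H^1(X_0(N)_{\Z/p^t\Z},\cO)$$
is the image of the class of this cover in coherent cohomology. Concretely, it is the class of the $\cO$-torsor whose local sections are the functions $\xi$ on $X'_{\Z/p^t\Z}$ satisfying
\begin{equation}\label{eq:torsor}
\xi|\langle a\rangle=\xi+\log a .
\end{equation}
Serre duality pairs $\fS$ with the differential $F\,dq/q$ attached to a $p$-integral cusp form $F$ of weight two on $\Gamma_0(N)$, and the result is written $\langle F,\fS\rangle$. Other conventions alter this pairing by a universal sign, which has no effect on Conjecture \ref{conj}.

\subsection{The main result}
Let $g$ be a cuspidal newform of weight one and level $d$ prime to $Np$, and let $g^*$ be the newform with the complex conjugate coefficients. Put
$$G=\Tr^{Nd}_N\bigl(g(z)g^*(Nz)\bigr),$$
the trace being taken from $\Gamma_0(Nd)$ to $\Gamma_0(N)$.

Realise the Artin representation $\rho_g$ over a number field with ring of integers $R$, and let $H$ be the field cut out by $\Ad(\rho_g)$. The Stark unit group $U_g$ consists of the $R$-linear maps
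$$u:\ R\text{-span of }\rho_g(G_\Q)\longrightarrow \cO_H^\times\otimes R$$
which kill the scalars and are $G_\Q$-equivariant, the action on the source being conjugation. This is the module $(\cO_H^\times\otimes\Ad^*(\rho_g)^\circ)^{G_\Q}$ of \cite{DHRV}, except that we invert no primes in $R$. Fix a prime $\cN$ of $\Qb$ above $N$ and a Frobenius element $\sigma_N$ at $\cN$, and set
$$\red_N(u)=u(\rho_g(\sigma_N))\bmod \cN\ \in\ (\Z/N\Z)^\times\otimes R.$$

\begin{conjecture}[{\cite{HV}, in the form of \cite[Conjecture 1.1]{DHRV}}]\label{conj}
One can find an integer $m\geq1$ and $u_g\in U_g$, both independent of $N$ and $p$, for which
$$m\cdot\langle G,\fS\rangle=\log(\red_N(u_g))\quad\text{in }R/p^t.$$
\end{conjecture}

We may enlarge $R$ to a ring of integers $R'$ when proving this, since an $R$-linear retraction $R'\to R$ turns a solution over $R'$ into one over $R$.

From now on $g$ is dihedral. Thus $g=\sum_\fb\psi_1(\fb)q^{\Nm\fb}$, where $\psi_1$ is a primitive ray class character, with finite conductor $\ff$, of a quadratic field $K$ of discriminant $D$. The level is $d=|D|\,\Nm\ff$.

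\begin{theorem}\label{thm:main}
Conjecture \ref{conj} holds in each of the following cases.
\begin{enumerate}
\item[(a)] $K$ is imaginary, $|D|$ is an odd prime and $\psi_1$ is unramified. One may take $m=24$.
\item[(b)] $K$ is real. One may take $m$ to divide a power of $6d$.
\end{enumerate}
\end{theorem}

The main result of \cite[Theorem 1.2]{DHRV} is Conjecture \ref{conj} in case (a), and in case (b) when $D$ is odd and $\ff$ divides $(\sqrt D)$. Its proof writes $G$ as the theta lift of a Heegner cycle, and identifies the adjoint lift of $\fS$ by comparing higher Eisenstein elements in several Hecke modules. That comparison rests on Mazur's study of the Eisenstein ideal \cite{Ma} and on a theorem of Emerton \cite{Em}. The primes $N$ for which both sides vanish are treated there by the triple product formula.

Lecouturier \cite{Le2} later replaced the theta lifts by the formulas of Waldspurger and Ichino. He allows more ramification, but assumes $t=1$ and obtains the identity up to a sign depending on $N$ and $p$. Zhang \cite{Zh} proved the conjecture for all imaginary dihedral forms, and announces work on the real case. Both papers use the higher Eisenstein elements of \cite{Le1} and \cite{DHRV}.

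\begin{remark}
In both cases $m$ is a unit modulo $p^t$. In case (b), $u_g$ is built from a unit of $K$ and a finite sum $C_g$ of Fourier coefficients. Unlike \cite{DHRV}, we do not relate this constant to $L$-values or bound its denominator independently of $g$, since Conjecture \ref{conj} requires neither.
\end{remark}

\subsection{Outline of the paper}
Suppose that a cusp form $F$ has been deformed, to first order and with poles at the cusps allowed, into a form whose nebentypus has derivative $\log$. Then $\langle F,\fS\rangle$ is the sum of the residues of the deformation. This is Lemma \ref{lem:res}, and we use it in two ways.

When $N$ splits in $K$, we deform the theta series $g^*$ by inserting $\log x$ into its defining sum. If $K$ is imaginary the result is holomorphic and has no residues. If $K$ is real, the summand fails to be invariant under a unit $\varepsilon$, and \S\ref{sec:indef} shows that modularity is restored by a polar term proportional to this failure. The residues are therefore proportional to $\log\varepsilon$.

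When $N$ is inert, $G$ vanishes if $K$ is real, and is a combination of theta series of supersingular elliptic curves if $K$ is imaginary. In \S\ref{sec:def} the residue formula is converted into a single rational function on $X_1(N)$. Comparing its reductions on the two components in characteristic $N$ evaluates $\fS$ on those theta series. The cases are assembled in \S\ref{sec:proof}.

Several ingredients have earlier sources. Lemma \ref{lem:trace}(a) and the trace identity \eqref{eq:trace} are versions of \cite[Lemma 2.7 and Theorem 2.2]{DHRV}, and the formula of Theorem \ref{thm:ss} also follows from \cite[\S4.6 and Theorem 5.4]{DHRV}. All three are proved here. Differentiating with respect to the nebentypus is the way higher Eisenstein series are built in \cite{Le1}. The use of supersingular annuli and of the diamond operators on $X_1(N)$ is in the spirit of de Shalit \cite{dS1,dS2}. The deformation for real $K$ is a discrete analogue of the mock modular forms of Charollois and Li \cite{CL}. To construct it we combine the theta series of G\"ottsche and Zagier \cite{GZ} with Borcherds' device of multiplying and dividing by $\Delta$ \cite[\S8]{Bo}. Li and Schwagenscheidt \cite{LS} use a similar device to bound denominators.

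\subsection{Notation}
We view $\Qb$ inside $\C$ and put $\be(x)=e^{2\pi ix}$. The map $\log$ extends uniquely to $\F_{N^2}^\times$, and is applied to algebraic numbers after reducing them modulo $\cN$. The coefficient of $q^n$ in a series $F$ is $a_n(F)$. A series is \emph{$p$-integral} if its coefficients are integral over $\Z_{(p)}$. A modular form is \emph{weakly holomorphic} if its poles lie at the cusps. We use the $q$-expansion principle freely. In particular, for forms of level prime to $p$, the action of $\SL_2(\Z)$ preserves $p$-integrality and congruences.

The ring of integers of $K$ is $\fo$, its narrow class group is $\cC$, its quadratic character is $\chi_K$, and its conjugation is $x\mapsto x'$.

\section{Residues and traces}

\subsection{The residue formula}
The operator $\langle a\rangle$ sends a point $(E,P)$ of $X_1(N)$ to $(E,aP)$. On forms it is given by any matrix of $\Gamma_0(N)$ with lower right entry congruent to $a$.

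\begin{lemma}\label{lem:res}
Let $F$ be a cusp form on $\Gamma_0(N)$ and $F'$ a weakly holomorphic form on $\Gamma_1(N)$, both $p$-integral of weight two. If $F'|\langle a\rangle\equiv F'+\log(a)F \pmod{p^t}$ for all $a$, then
$$\langle F,\fS\rangle\equiv\sum_{\gamma\in\Gamma_0(N)\backslash\SL_2(\Z)}a_0(F'|\gamma)\pmod{p^t}.$$
\end{lemma}

\begin{proof}
The kernel of $\log$ has order prime to $p$, so after averaging we may view $F'$ as a differential on $X'$ with poles at the cusps. Work modulo $p^t$. Since $F$ is cuspidal, the right side does not depend on the coset representatives. It is the sum of the residues of $F'$ at one cusp above $\infty$ and one cusp above $0$.

Choose solutions $\xi$ and $\xi^\circ$ of \eqref{eq:torsor}, over the affine curve $Y_0(N)$ and over an affine neighbourhood of the cusps respectively. By the \v{C}ech description of Serre duality, $\langle F,\fS\rangle$ is the sum of the residues of $(\xi-\xi^\circ)F$ at $0$ and $\infty$. Now
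$$(\xi-\xi^\circ)F=F'-\xi^\circ F-(F'-\xi F).$$
The second term is regular at the cusps. The third is invariant under the diamond operators, so it descends to $Y_0(N)$ and its two residues add up to zero.
\end{proof}

\subsection{Setup on theta series}\label{sec:weil}
Let $(V,Q)$ be a quadratic space over $\Q$ of even dimension and signature $(b^+,b^-)$, and put $x\cdot y=Q(x+y)-Q(x)-Q(y)$. A lattice is \emph{even} if $Q$ is integral on it. Let $\cS(V)$ be the space of functions on $V$ which, for some even lattice $L$, are supported on the dual lattice $L^\vee$ and are $L$-periodic. The Weil representation is the right action of $\SL_2(\Z)$ on $\cS(V)$ in which $T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $S=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ act on functions on $L^\vee/L$ by
$$(\phi|T)(x)=\be(Q(x))\phi(x),\qquad
(\phi|S)(x)=\frac{\be((b^--b^+)/8)}{[L^\vee:L]^{1/2}}\sum_{y\in L^\vee/L}\be(-x\cdot y)\phi(y).$$
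A linear map from $\cS(V)$ to modular forms is \emph{equivariant} if it commutes with $\SL_2(\Z)$. We need four classical facts; see \cite{We}, \cite[\S4]{Sc}, \cite[\S4]{Bo} and \cite{He} respectively.

\begin{enumerate}
\item[(W1)] The action commutes with isometries and takes orthogonal sums to tensor products. It is the tensor product of actions of the groups $\SL_2(\Z_\ell)$ on the Schwartz spaces $\cS(V\otimes\Q_\ell)$. These are given by the same formulas, with a local constant in place of $\be((b^--b^+)/8)$, and they fix the characteristic function of any even self-dual lattice.
\item[(W2)] Let $V=K$ with a multiple of the norm form, and let $L$ be even of level dividing $n$. If $\phi$ is a function on $L^\vee/L$ supported where $Q$ is integral, then $(\phi|\gamma)(x)=\chi_K(a)\phi(ax)$ for every $\gamma\in\Gamma_0(n)$ with lower right entry $a$.
\item[(W3)] If $V$ is positive definite and $\lambda$ is a linear form, then $\sum\phi(x)q^{Q(x)}$ and $\sum\lambda(x)\phi(x)q^{Q(x)}$ are modular forms of weights $b^+/2$ and $b^+/2+1$, equivariant in $\phi$.
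\item[(W4)] If $V=\Q^2$ and $Q(u,v)=uv$, then $\frac12\sum(\sgn u+\sgn v)\phi(u,v)q^{uv}$ is a modular form of weight one, equivariant in $\phi$. Here the sums along the axes are defined by inserting $|u|^{-s}$ or $|v|^{-s}$ and continuing to $s=0$.
\end{enumerate}
For $\phi=1_{a+\Z}(u)1_\Z(v)\be(bv)$, the series in (W4) is $-1/2\pi i$ times Hecke's weight one Eisenstein series with characteristic $(a,b)$. These functions and their images under the isometries $(u,v)\mapsto(nu,v/n)$ span $\cS(\Q^2)$.

\begin{lemma}\label{lem:trace}
Let $\ell$ be a prime and $V_\ell=V\otimes\Q_\ell$.
\begin{enumerate}
\item[(a)] Let $L\subset V_\ell$ have index $\ell$ in two distinct even self-dual lattices $M$ and $M'$. Then the trace of $1_L$ from $\Gamma_0(\ell)$ to $\SL_2(\Z_\ell)$ is
$$1_L+\sum_{j=0}^{\ell-1}1_L|ST^j=1_M+1_{M'}.$$
\item[(b)] If $V_\ell$ is anisotropic of dimension four, no nonzero vector of $\cS(V_\ell)$ is fixed by $\SL_2(\Z_\ell)$.
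\end{enumerate}
\end{lemma}

\begin{proof}
(a) The local constant is $1$ because $1_M$ is fixed, so $1_L|S=\ell^{-1}1_{L^\vee}$. The sum over $j$ is thus the characteristic function of $\{x\in L^\vee:Q(x)\in\Z_\ell\}$. This set is $M\cup M'$, since $L^\vee/L=M/L\oplus M'/L$ is a hyperbolic plane. Finally $M\cap M'=L$.

(b) The set $M=\{x:Q(x)\in\Z_\ell\}$ is a lattice, and $M^\vee\ne M$ because even self-dual lattices of rank four are isotropic. A function fixed by $T$ is supported on $M$. If it is also fixed by $S$, it is $M^\vee$-periodic, hence zero.
\end{proof}

\section{The Shimura class and definite theta series}\label{sec:def}

\subsection{Statement of the formula}
Let $A$ and $E$ be elliptic curves over $\Qb$ with supersingular reductions $\bar A$ and $\bar E$ at $\cN$. With the degree form, $\Hom(\bar A,\bar E)$ is an even lattice of rank four, discriminant $N^2$ and level $N$. Its theta series $\theta(A,E)$ has weight two on $\Gamma_0(N)$ and constant term $1$ \cite[\S\S1--2]{Gr}, so the difference of two such series is a cusp form. For an isogeny $\varphi:E_1\to E_2$ put
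$$\Delta(\varphi)=\Delta(E_2,\omega)/\Delta(E_1,\varphi^*\omega),$$
where $\omega$ is any nonzero invariant differential. If the curves have supersingular reduction and $N\nmid\deg\varphi$, this number reduces into $\F_{N^2}^\times$, because supersingular curves and their isogenies can be defined over $\F_{N^2}$.

\begin{theorem}\label{thm:ss}
Let $A,E_1,E_2$ have supersingular reduction at $\cN$, and let $\varphi:E_1\to E_2$ be an isogeny of degree prime to $N$. Then
$$\langle\theta(A,E_2)-\theta(A,E_1),\fS\rangle=\log\deg\varphi-\tfrac16\log\Delta(\varphi).$$
\end{theorem}

For the proof, choose a primitive root $r$ modulo $N$ with $\log r=1$, and put $\tau=\langle r\rangle$. It acts on forms by pullback and on divisors by pushforward. For $b\in(\Z/N\Z)^\times/\pm1$, let $0_b$ be the cusp of $X_1(N)$ given by the Tate curve $\mathbb{G}_m/q^{N\Z}$ and the point $q^b$. These are the cusps above $0$, and $q$ is a local parameter at each of them.

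\subsection{A Hecke operator representing the Shimura class}

\begin{proposition}\label{prop:hecke}
There are an integer $e$ prime to $p$ and a finite sum $\Lambda=\sum_{N\nmid n}c_na_n$, with $n\geq1$ and $c_n\in\Z$, such that:
\begin{enumerate}
\item[(i)] $\Lambda(\tau F-F)=e\,a_0(F)$ for every $F\in M_2(\Gamma_1(N))$ vanishing at all the cusps $0_b$;
\item[(ii)] $\Lambda(F)\equiv e\,\langle F,\fS\rangle\pmod{p^t}$ for every $F\in S_2(\Gamma_0(N))$ with integer coefficients.
\end{enumerate}
\end{proposition}

\begin{proof}
Use the model of $X_1(N)$ over $\Z_{(p)}$ in which the $k=(N-1)/2$ cusps above $\infty$ are rational. The cover $X'$ is \'etale over the affine curve $X_0(N)-\{\infty\}$, so its trace map is surjective there, and $X_1(N)\to X'$ has degree prime to $p$. Hence some function $f$ on $X_1(N)_{\Z_{(p)}}$, with poles only above $\infty$, satisfies $\sum_{i=0}^{k-1}\tau^if=1$.

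The forms in (i) with coefficients in $\Z_{(p)}$ make up a $\tau$-stable $\Z_{(p)}$-structure $\cM$ on the space of all such forms. Define $\Lambda_0:\cM\to\Z_{(p)}$ by
$$\Lambda_0(F)=-\sum_{0\leq j<i<k}a_0(\tau^if\cdot\tau^jF).$$
For $\tau F-F$ the sum over $j$ telescopes, and the residue theorem for $fF\,dq/q$ gives
$$\Lambda_0(\tau F-F)=a_0(F)-\sum_{i=0}^{k-1}a_0(\tau^i(fF))=a_0(F).$$
The function $\xi=-\sum_{i=0}^{k-1}i\,\tau^if$ satisfies $\tau\xi-\xi=1-kf\equiv1\pmod{p^t}$. For $F$ as in (ii), Lemma \ref{lem:res} with $F'=\xi F$ therefore gives $\langle F,\fS\rangle\equiv a_0(\xi F)=\Lambda_0(F)$.

It remains to see that the $a_n$ with $N\nmid n$ generate the dual of $\cM$, for then $\Lambda$ is obtained from $\Lambda_0$ by clearing denominators. By Nakayama's lemma we must show that if they all vanish modulo $p$ on $F\in\cM$, then $F\equiv0$. The form $F(z/N)$ on $\Gamma(N)$ is fixed by $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$, and modulo $p$ it is also fixed by $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Its reduction thus has weight two and level one. In characteristic $p\geq5$ the forms of level one are polynomials in the Eisenstein series of weights $4$ and $6$, so the reduction is zero.
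\end{proof}

For $N\nmid n$ let $T_n(E,P)=\sum_{\#C=n}(E/C,P)$ be the Hecke correspondence, which induces the usual $T_n$ on forms of weight two. Put $\bT=\sum c_nT_n$.

\subsection{A principal divisor}
For a point $P\neq0$ of $E:y^2=x^3+a x+b$, the quantity $v(E,P)=y(P)^4/\Delta(E,dx/2y)$ does not depend on the equation. Fix a primitive $N$-th root of unity $\zeta$. Given $(E,P)\in Y_1(N)$, put $E'=E/\langle P\rangle$, and let $P'\in E'$ be the image of any point of $E[N]$ whose Weil pairing with $P$ is $\zeta$. The function
$$\Upsilon(E,P)=(1-\zeta)^{12}\,v(E,P)\,v(E',P')$$
has no zeros or poles on $Y_1(N)$. Let $\dv_0\Upsilon$ be the part of its divisor lying above $0$.

\begin{proposition}\label{prop:principal}
For every $x\in Y_1(N)(\Qb)$, the divisor $12(\tau-1)\bT x-e\dv_0\Upsilon$ is principal.
\end{proposition}

\begin{proof}
For a cusp form $F$ of weight two, Proposition \ref{prop:hecke}(i) gives
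$$a_n(\bT(\tau-1)F)=\Lambda((\tau-1)T_nF)=0\qquad(n\geq1).$$
So $(\tau-1)\bT$ kills the holomorphic differentials. By Abel's theorem it takes divisors of degree zero to principal divisors, and it suffices to prove that
\begin{equation}\label{eq:cusps}
(\tau-1)\bT(16\cdot0_1-4\cdot0_{1/2})=e\dv_0\Upsilon .
\end{equation}

For $0<b<N$ put
$$\nu(b)=\frac{b^2}{2N}-\frac b2+\frac{N+1}{12},\qquad
\cE_b=\frac1{12}-\nu(b)+\sum_{n\geq1}\Bigl(\sum_{j\mid n,\ j\equiv\pm b\ (N)}j\Bigr)q^n .$$
Both depend only on the class of $b$ in $(\Z/N\Z)^\times/\pm1$. For a character $\chi$ of this group, $\sum_b\chi(b)\cE_b$ is the classical Eisenstein series $\frac12L(-1,\chi)+\sum_n\sum_{j\mid n}\chi(j)j\,q^n$. It has nebentypus $\chi$, and vanishes at the cusps above $0$ if $\chi\neq1$. Hence $\tau\cE_b=\cE_{b/r}$. Moreover, subtracting from $\cE_b$ the average of all these series, which is $\tau$-invariant, leaves a form that vanishes above $0$ and has constant term $-\nu(b)$.

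Listing the subgroups of the Tate curve gives
$$T_n0_c=\sum_{j\mid n}j\cdot0_{cj}=\sum_ba_n(\cE_{b/c})\,0_b.$$
The coefficient of $0_b$ in $(\tau-1)\bT0_c$ is therefore $\Lambda((\tau-1)\cE_{b/c})=-e\,\nu(b/c)$. For $0<b<N/2$, its coefficient on the left of \eqref{eq:cusps} is
$$e\,(4\nu(2b)-16\nu(b))=e\,(4b-N-1).$$

On a Tate curve with parameter $\mathsf q$, the point $w$ has $2y=\sum_{i\in\Z}\mathsf q^iw(1+\mathsf q^iw)(1-\mathsf q^iw)^{-3}$. At $0_b$ we have $(\mathsf q,w)=(q^N,q^b)$ for $(E,P)$, while $\mathsf q=q$ and $w$ is a primitive $N$-th root of unity for $(E',P')$. So $v(E,P)$ has order $4b-N$ and $v(E',P')$ has order $-1$. This proves \eqref{eq:cusps}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ss}}
Let $X$ be the cover of $X_1(N)$ which also records a basis of $E[3]$ with given Weil pairing. It is unramified outside the cusps, and we pull back all functions and divisors to it. Let $\cO$ be the ring of integers of a sufficiently large finite extension of the completed maximal unramified extension of $\Q_N$, and write $z=-x/y$ for the parameter of the formal group. We use the following description of $X$ over $\cO$; see \cite[V.2]{DR} and \cite[\S\S5.4, 10.9, 13.11]{KM}.

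\begin{quote}
There is a proper flat model whose special fibre is the union of two smooth irreducible curves $I_0$ and $I_\infty$, on which $P'=0$ and $P=0$ respectively. The cusps above $0$ and $\infty$ specialise to smooth points of the fibre lying on $I_0$ and $I_\infty$ respectively. The two curves cross at one node for each supersingular curve with level $3$ structure. The completed local ring at a node is $\cO[[s,s']]/(ss'-(1-\zeta))$, where $s=z(P)$ and $s'$ is a unit times $z(P')$.
\end{quote}

The points specialising to a node thus form the annulus $|1-\zeta|<|s|<1$. The automorphism $\tau$ preserves both components and fixes each node, and $\tau^*s/s$ takes the value $r$ at the node. Since $y=-z^{-3}(1+\cdots)$ with integral coefficients, $\Upsilon$ is a unit at each node.

Choose $P_A\in A$ of order $N$ and put $Z=12\,\bT(A,P_A)$, a divisor supported in the annuli. By Proposition \ref{prop:principal} there is a function $\Psi$ with
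$$\dv\Psi=(\tau-1)Z-e\dv_0\Upsilon.$$
Scale it to have nonzero reduction $\Psi_0$ on $I_0$. The divisor of $\prod_{i=0}^{N-2}\tau^i\Psi$ is zero by \eqref{eq:cusps}, so this product is constant. As $\tau$ fixes the nodes, $\Psi_0$ has order zero at each of them.

Let $\sum n_i(x_i)$ be the part of $Z$ in the annulus of a node $o$, and put $\deg_oZ=\sum n_i$. A rational function without zeros or poles on the annulus is the product of a constant, a power of $s$ and a unit of the completed local ring. By the last paragraph, it follows that
$$\Psi=(\text{unit})\cdot\prod_i\left(\frac{s-s(\tau x_i)}{s-s(x_i)}\right)^{n_i}.$$
Each quotient reduces to $1$ on $I_0$. It reduces to $r$ on $I_\infty$, because
$$\frac{s-s(\tau x_i)}{s-s(x_i)}=\frac{s(\tau x_i)}{s(x_i)}\cdot\frac{s'-s'(\tau x_i)}{s'-s'(x_i)}.$$
So $\Psi$ has a nonzero reduction $\Psi_\infty$ on $I_\infty$, and $\Psi_\infty(o)=r^{\deg_oZ}\Psi_0(o)$. The functions $\Psi_\infty$ on $I_\infty$ and $\Psi_0\Upsilon^e$ on $I_0$ have no zeros or poles, and are therefore constant. We conclude that
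\begin{equation}\label{eq:nodes}
r^{\deg_oZ}\,\Upsilon(o)^{-e}\in\overline{\F}_N^\times\quad\text{is independent of the node }o.
\end{equation}

It remains to evaluate the two factors. Suppose that $o$ lies above $\bar E$. The points of its annulus above $(A/C,P_A)$ correspond to the isomorphisms $\overline{A/C}\simeq\bar E$, by transport of the level $3$ structure. So the points of $T_n(A,P_A)$ in the annulus correspond to the isogenies $\bar A\to\bar E$ of degree $n$, and
\begin{equation}\label{eq:degree}
\deg_oZ=12\,\Lambda(\theta(A,E)).
\end{equation}

Next take $P_1\in E_1$ of order $N$ and $P_2=\varphi P_1$. Write $a\approx b$ if $a/b$ reduces to $1$. Choose integral Weierstrass equations of good reduction whose differentials correspond under $\varphi$. Then $z(P_2)\approx z(P_1)$, so that
$$v(E_2,P_2)\approx\Delta(\varphi)^{-1}v(E_1,P_1).$$
The induced isogeny $\varphi':E_1'\to E_2'$ sends $P_1'$ to $\deg\varphi\cdot P_2'$. It reduces to the Frobenius twist of $\varphi$, whence $\Delta(\varphi')\approx\Delta(\varphi)^N$. Applying the last display to $\varphi'$, and to multiplication by $\deg\varphi$, we get
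$$v(E_2',P_2')\approx(\deg\varphi)^{12}\Delta(\varphi)^{-N}v(E_1',P_1').$$
Now compare \eqref{eq:nodes} at nodes above $\bar E_1$ and $\bar E_2$. With \eqref{eq:degree} this gives
$$r^{12\,\Lambda(\theta(A,E_2)-\theta(A,E_1))}\approx\bigl((\deg\varphi)^{12}\Delta(\varphi)^{-N-1}\bigr)^e .$$
Take logarithms, use Proposition \ref{prop:hecke}(ii) and $N+1\equiv2\pmod{p^t}$, and divide by $12e$. \qed

\section{Indefinite theta series with poles}\label{sec:indef}

Hecke's theta series of a real quadratic field is defined only for functions invariant under a unit of infinite order. In this section we extend it to all functions, at the cost of poles at the cusps.

\subsection{Setup and statement}
Let $K\subset\mathbb{R}$ be real quadratic, and let $V$ be $K$ with a positive rational multiple of the norm form. Give $\Q^{24}$ the form $\frac1{24}\sum n_i^2$, and define $\phi_\Delta(n)=\prod_i\frac12\bigl(\frac{12}{n_i}\bigr)$ on $\Z^{24}$, extended by zero. Euler's formula for $\eta$ shows that the theta series of $\phi_\Delta$ is $\eta^{24}=\Delta$. The vector $\phi_\Delta$ is fixed by $\SL_2(\Z)$, because $n_i^2\equiv1\pmod{24}$ on its support and $\bigl(\frac{12}{\cdot}\bigr)$ is its own finite Fourier transform.

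The space $W=V\oplus\Q^{24}$ has signature $(25,1)$. Write $\bar c\in V$ for the projection of $c\in W$, and consider the half cone
$$\cK=\{c\in W:\ Q(c)\leq0,\ \ \bar c>0>\bar c\,'\}.$$
By the four squares theorem, every vector of $\cK\cap V$ is the projection of an isotropic vector. Isometries of $V$ are extended to $W$ by the identity on $\Q^{24}$.

\begin{proposition}\label{prop:mu}
To each isotropic $c\in\cK$ one can attach a linear map $\mu_c$, from $\cS(V)$ to formal Laurent series in fractional powers of $q$, with the following properties.
\begin{enumerate}
\item[(a)] For isotropic $c_1,c_2\in\cK$, the series
$$\mu_{c_1}(\phi)-\mu_{c_2}(\phi)+\sum_{x\in V}\frac{\sgn(\bar c_1\cdot x)-\sgn(\bar c_2\cdot x)}2\,\phi(x)q^{Q(x)}$$
is a weakly holomorphic form of weight one, equivariant in $\phi$. The last sum involves only positive powers of $q$.
\item[(b)] If $\iota$ is an isometry between two such spaces, given by multiplication by a totally positive element, then $\mu_{\iota c}(\phi)=\mu_c(\phi\circ\iota)$.
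\item[(c)] Let $p\geq5$ be any prime and $L\subset V$ an even lattice which is self-dual at $p$. One can choose $c$ so that $\mu_c(\phi|\gamma)$ is $p$-integral for every $\gamma\in\SL_2(\Z)$ and every $\phi$ which has $p$-integral values and has component $1_{L\otimes\Z_p}$ at $p$.
\end{enumerate}
\end{proposition}

Let $\varepsilon>1$ generate the totally positive units of $\fo$. Taking $(c_1,c_2)=(\varepsilon c,c)$, we obtain an equivariant map from $\cS(V)$ to weakly holomorphic forms of weight one:
\begin{equation}\label{eq:vartheta}
\vartheta(\phi)=\mu_c(\phi\circ\varepsilon-\phi)+\sum_{x\in\Sigma}\sgn(x)\phi(x)q^{Q(x)}.
\end{equation}
Here $\Sigma$ is the sector $|\bar c/\bar c\,'|\leq x/x'\leq\varepsilon^2|\bar c/\bar c\,'|$, with boundary points counted with weight $\frac12$. It is a fundamental domain for $\varepsilon^\Z$ on $\{Q>0\}$. If $\phi\circ\varepsilon=\phi$, then $\vartheta(\phi)$ is Hecke's theta series.

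\subsection{Proof of Proposition \ref{prop:mu}}
For any $c_1,c_2\in\cK$ and $\Phi\in\cS(W)$ consider
$$\Theta(c_1,c_2;\Phi)=\sum_{w\in W}\frac{\sgn(c_1\cdot w)-\sgn(c_2\cdot w)}2\,\Phi(w)q^{Q(w)}.$$
We first give this a meaning. It is zero if $c_1$ and $c_2$ are proportional. Otherwise $c_1\cdot c_2<0$, and they span a plane $\Pi$ of signature $(1,1)$ with $\Pi^\perp$ positive definite. Putting $u_i=c_i\cdot w$, the value of $Q$ on the projection of $w$ to $\Pi$ is
$$\frac{(c_1\cdot c_2)u_1u_2-Q(c_2)u_1^2-Q(c_1)u_2^2}{(c_1\cdot c_2)^2-4Q(c_1)Q(c_2)}.$$
Only terms with $u_1u_2\leq0$ occur, and for these the three summands are nonnegative. The terms of bounded exponent are therefore finite in number, except that an isotropic $c_i$ contributes finitely many lines $w+\Q c_i\subset c_i^\perp$. Along such a line $Q$ is constant, and the summand is eventually periodic in both directions.

For $b\in W$ with $b\cdot c_i\neq0$, we can sum along the line by inserting $|b\cdot w|^{-s}$ in the distant terms and continuing to $s=0$. By the value of the Hurwitz zeta function at $0$, this counts a progression $\{w+j\kappa c_i\}_{j\geq0}$, where $\kappa\in\Q^\times$, as having
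\begin{equation}\label{eq:count}
\frac12-\frac{b\cdot w}{\kappa\,(b\cdot c_i)}
\end{equation}
elements. We define $\Theta$ using $b=\bar c_i$. As this choice depends on $c_i$ alone,
\begin{equation}\label{eq:cocycle}
\Theta(c_1,c_2;\Phi)+\Theta(c_2,c_3;\Phi)=\Theta(c_1,c_3;\Phi).
\end{equation}

\begin{lemma}\label{lem:cone}
If $c_1$ and $c_2$ are isotropic, $\Theta(c_1,c_2;\Phi)$ is a modular form of weight $13$, equivariant in $\Phi$.
\end{lemma}

\begin{proof}
We may assume $\Phi=\Phi_1\otimes\Phi_2$ with $\Phi_1\in\cS(\Pi)$ and $\Phi_2\in\cS(\Pi^\perp)$. Suppose first that we use $b=c_2$ on the lines parallel to $c_1$, and $b=c_1$ on those parallel to $c_2$. The sum is then the Eisenstein series (W4) of $\Phi_1$ times the theta series of $\Phi_2$, which is equivariant of weight $1+12$.

Now change $b$ from $c_2$ to $\bar c_1$ on the line $w+\Q c_1$, where $w\in\Pi^\perp$. This adds $\lambda(w)/\kappa$ to \eqref{eq:count} for every progression on the line, where $\lambda(w)=-(\bar c_1\cdot w)/(\bar c_1\cdot c_1)$. Far along the progression the sign factor is $\frac12\sgn\kappa$. The total change is thus
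$$\Bigl(\frac1\kappa\sum_{a\in\Q/\kappa\Z}\Phi_1(ac_1)\Bigr)\cdot\sum_{w\in\Pi^\perp}\lambda(w)\Phi_2(w)q^{Q(w)},$$
for any $\kappa>0$ such that $\kappa c_1$ is a period of $\Phi_1$. The first factor is the integral of $\Phi_1$ along an isotropic line. It is invariant under $T$, and under $S$ because the line is its own orthogonal in $\Pi$. The second factor is equivariant of weight $13$ by (W3). The lines parallel to $c_2$ are treated in the same way.
\end{proof}

Define
$$\mu_c(\phi)=\Delta^{-1}\,\Theta(c,\bar c;\phi\otimes\phi_\Delta).$$
The last sum in (a) is $\Delta^{-1}\Theta(\bar c_1,\bar c_2;\phi\otimes\phi_\Delta)$, and its exponents are positive by the formula for $Q$ above. By \eqref{eq:cocycle} the whole series is $\Delta^{-1}\Theta(c_1,c_2;\phi\otimes\phi_\Delta)$, so (a) follows from Lemma \ref{lem:cone}. Part (b) holds by transport of structure.

For (c), choose $\bar c\in L\cap\cK$ with $p\nmid Q(\bar c)$, and lift it to an isotropic $c\in L\oplus\Z^{24}$ by the four squares theorem. The formulas for $S$ and $T$ show that the hypotheses on $\phi$ are preserved by $\SL_2(\Z)$. The function $\phi\otimes\phi_\Delta$ has a period $\kappa c$ with $\kappa$ a $p$-adic unit, and $\bar c\cdot w$ is $p$-integral on its support. Since $\bar c\cdot c=2Q(\bar c)$ is prime to $p$, the counts \eqref{eq:count} are $p$-integral. \qed

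\section{Proof of the main theorem}\label{sec:proof}

\subsection{Elliptic units}\label{sec:units}
Assume the hypotheses of Theorem \ref{thm:main}(a). Then $h=\#\cC$ is odd and $\psi=\psi_1^2$ is nontrivial. In particular $h>1$ and $\fo^\times=\{\pm1\}$.

We recall some facts on complex multiplication \cite[Chapters 10 and 12]{La}. The group $\cC$ acts simply transitively on the elliptic curves over $\Qb$ with endomorphism ring $\fo$, by $\fa A=A/A[\fa]$. The group $G_K$ acts on them through the Artin map, and $\sigma(\fa A)=\fa^{-1}\sigma(A)$ for $\sigma\notin G_K$. If $\varphi:A\to B$ has kernel $A[\fa]$, then $\Delta(\varphi)$ lies in the Hilbert class field and generates $\fa^{12}$ there. Writing $\fa^h=(a)$, we obtain Siegel's unit
$$\delta(A,B)=\Delta(\varphi)^h/a^{12}.$$
It does not depend on $\varphi$, commutes with $G_\Q$, and satisfies $\delta(A,B)\delta(B,C)=\delta(A,C)$. Put
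$$u_\psi(A)=\sum_{\fb\in\cC}\delta(A,\fb A)\otimes\psi(\fb).$$
As $\sum\psi(\fb)=0$, we have $u_\psi(\fc A)=\psi(\fc)^{-1}u_\psi(A)$. In particular $u_\psi(A)$ is fixed by $\ker\psi$, and lies in $\cO_H^\times\otimes R$.

The element $u_g$ must be chosen independently of $N$, a point stressed in \cite{Le2}. Since $h$ is odd, each $\sigma\notin G_K$ fixes exactly one of our curves, say $A_\sigma$.

\begin{lemma}\label{lem:ug}
There is $u_g\in U_g$ which vanishes on $\rho_g(G_K)$ and satisfies
$$u_g(\rho_g(\sigma))=-u_\psi(A_\sigma)-u_{\psi^{-1}}(A_\sigma)\qquad(\sigma\notin G_K).$$
\end{lemma}

\begin{proof}
This rule is visibly equivariant, so we need only see that it is linear in the off-diagonal entries of $\rho_g(\sigma)$, in a basis diagonalising $G_K$. Write $\sigma=\gamma\sigma_\infty$ with $\gamma\in G_K$ and $\sigma_\infty$ complex conjugation. We may take these entries to be $\psi_1(\gamma)^{\pm1}$. We have $A_\sigma=\fc A_{\sigma_\infty}$, where $\fc^2$ is the class of $\gamma$, and so $u_{\psi^{\pm1}}(A_\sigma)=\psi_1(\gamma)^{\mp1}u_{\psi^{\pm1}}(A_{\sigma_\infty})$.
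\end{proof}

\subsection{The deformation at a split prime}\label{sec:split}
This subsection applies to both cases of Theorem \ref{thm:main}. Let $\chi_\ff$ be the character modulo $\ff$ with $\psi_1((x))=\chi_\ff(x)$ for totally positive $x$, extended by zero. The nebentypus of $g$ is the odd character $\chi_K\chi_\ff|_\Z$. For a fractional ideal $\fa$ prime to $\ff$, put
$$V_\fa=(K,\ xx'/\Nm\fa),\qquad\phi_\fa=\psi_1(\fa)\,\overline{\chi}_\ff\cdot1_\fa\in\cS(V_\fa).$$
By (W2), applied to the lattice $\fa\ff$, the tensor $g\otimes\phi_\fa$ is fixed by $\Gamma_0(d)$.

If $K$ is imaginary, let $\vartheta(\phi)=\sum\phi(x)q^{Q(x)}$. If $K$ is real, define $\vartheta$ by \eqref{eq:vartheta}, with $c$ chosen as in Proposition \ref{prop:mu}(c) for $L=\fa$; in this case $\phi_\fa$ is odd and $\varepsilon$-invariant. Let $\fa$ run through representatives of $\cC$. Writing integral ideals in the form $x\fa^{-1}$, we find in both cases that
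\begin{equation}\label{eq:gstar}
\sum_\fa\vartheta(\phi_\fa)=2g^*.
\end{equation}

Suppose now that $N=\fN\fN'$ splits, with $\fN$ below $\cN$, and put $\alpha=\psi_1(\fN)$, $\beta=\psi_1(\fN')$. Identify $\fa/\fa\fN$ with $\F_N$. For a function $\lambda:\F_N\to\Z$ define
$$\phi_{\fa,\lambda}(x)=\phi_\fa(x)\lambda(x\bmod\fa\fN),\qquad
F_\lambda=\sum_\fa\Tr\bigl(g\cdot\vartheta(\phi_{\fa,\lambda})\bigr),$$
where the trace is from $\Gamma_0(d)\cap\Gamma_1(N)$ to $\Gamma_1(N)$. By (W2) for the lattice $\fa\ff\fN$, this makes sense and $F_\lambda|\langle a\rangle=F_{\lambda(a\,\cdot)}$. The form $F_\lambda$ is $p$-integral and depends linearly on $\lambda$.

Let $\lambda_0$ be the characteristic function of $\F_N^\times$, and let $\lambda_1$ be an integer lift of $\log$ with $\lambda_1(0)=0$. Then
\begin{equation}\label{eq:lambda}
\lambda_1(a\,\cdot)\equiv\lambda_1+\log(a)\lambda_0\pmod{p^t}.
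\end{equation}
Inserting $\lambda_0$ in \eqref{eq:gstar} removes the ideals divisible by $\fN$, and so yields $2g^*(z)-2\alpha^{-1}g^*(Nz)$. The trace of $gg^*$ is a cusp form of weight two and level one, hence zero. So $F_{\lambda_0}=-2\alpha^{-1}G$, and Lemma \ref{lem:res} with $F'=F_{\lambda_1}$ gives
\begin{equation}\label{eq:split}
-2\alpha^{-1}\langle G,\fS\rangle\equiv\sum_\fa\ \sum_{\gamma\in\Gamma_0(Nd)\backslash\SL_2(\Z)}a_0\bigl(g|\gamma\cdot\vartheta(\phi_{\fa,\lambda_1}|\gamma)\bigr)\pmod{p^t}.
\end{equation}

\subsection{Proof of Theorem \ref{thm:main} for definite theta series}
We show that $24\langle G,\fS\rangle=\log(\red_N(u_g))$, with $u_g$ as in Lemma \ref{lem:ug}.

If $N$ splits, then $\sigma_N\in G_K$ and $\red_N(u_g)=0$. Every term of \eqref{eq:split} is also zero, because $g$ is cuspidal and the theta series are holomorphic at the cusps.

Let $N$ be inert, so that the curves of \S\ref{sec:units} have supersingular reduction, and put $A=A_{\sigma_N}$. Write $\theta_\fa=\theta_{\fa^{-1}}$ for the theta series of the lattice $\fa\subset V_\fa$. We claim that
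\begin{equation}\label{eq:trace}
\Tr^{N|D|}_N\bigl(\theta_{\fb/\fa}(z)\,\theta_{\fa\fb}(Nz)\bigr)=2\,\theta(\fa A,\fb A).
\end{equation}
Since $\sigma_N(\fa A)=\fa^{-1}A$, the Frobenius isogeny $\mathrm{Fr}$ maps the reduction of $\fa A$ to that of $\fa^{-1}A$, and it is conjugate-linear for the action of $\fo$. So $M=\Hom(\overline{\fa A},\overline{\fb A})$ contains
$$L=\Hom(\fa A,\fb A)\ \oplus\ \Hom(\fa^{-1}A,\fb A)\circ\mathrm{Fr}.$$
Conjugation by $\sqrt D$ is an isometry $\iota$ of $M\otimes\Q$ which acts by $1$ and $-1$ on the two summands. They are therefore orthogonal. Thus $L$ has theta series $\theta_{\fb/\fa}(z)\theta_{\fa\fb}(Nz)$ and discriminant $N^2D^2$, and its index in $M$ is the prime $\ell=|D|$. We have $\iota M\neq M$, for otherwise $M\otimes\Z_\ell$ would split into two self-dual lattices, in planes whose discriminants have odd valuation. By Lemma \ref{lem:trace}(a) the trace of $1_L$ is $1_M+1_{\iota M}$, which proves \eqref{eq:trace}.

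We have $2g=2g^*=\sum\psi_1(\fa)\theta_\fa$, and $(\fa,\fb)\mapsto(\fb/\fa,\fa\fb)$ permutes $\cC\times\cC$ because $h$ is odd. From \eqref{eq:trace} and $\sum\psi(\fb)=0$ we get
$$2G=\sum_{\fa,\fb\in\cC}\psi(\fb)\bigl(\theta(\fa A,\fb A)-\theta(\fa A,A)\bigr).$$
Represent $\fb$ by an integral ideal prime to $N$, with $\fb^h=(b)$, and let $\varphi:A\to\fb A$ be the quotient map. Then $h\log\deg\varphi=\log(bb')=2\log b$, since $b'\equiv b^N$ modulo $\cN$. By Theorem \ref{thm:ss},
$$\sum_{\fa\in\cC}\langle\theta(\fa A,\fb A)-\theta(\fa A,A),\fS\rangle=2\log b-\tfrac h6\log\Delta(\varphi)=-\tfrac16\log\delta(A,\fb A).$$
Hence $12\langle G,\fS\rangle=-\log u_\psi(A)$. Replacing $\psi_1$ by its inverse does not change $g$, so the same identity holds for $\psi^{-1}$. The sum of the two identities is the required formula. \qed

\subsection{Proof of Theorem \ref{thm:main} for indefinite theta series}
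Let $K$ be real. For $\fa$ prime to $\ff$ define
$$C_\fa=\sum_{\gamma\in\Gamma_0(d)\backslash\SL_2(\Z)}a_0\bigl(g|\gamma\cdot\mu_c(\phi_\fa|\gamma)\bigr).$$
By Proposition \ref{prop:mu}(a), changing $c$ changes $C_\fa$ by the constant term of a weakly holomorphic form of weight two and level one. This is zero by the residue theorem, so $C_\fa$ is independent of $c$. Part (b) of the same proposition now shows that $C_\fa$ depends only on the class of $\fa$ in $\cC$, and part (c) shows that it is an algebraic number, integral at all primes not dividing $6d$.

Put $C_g=\sum_{\fa\in\cC}C_\fa$, which involves neither $N$ nor $p$. Enlarging $R$, choose a power $m_0$ of $6d$ with $m_0C_g\in R$. In a basis where $G_K$ acts by $\psi_1$ and its conjugate, in this order, define
$$u_g(X)=\varepsilon\otimes m_0C_g\,(X_{22}-X_{11}).$$
Elements outside $G_K$ invert $\varepsilon$ and exchange the diagonal entries, so $u_g\in U_g$. We show that $2m_0\langle G,\fS\rangle=\log(\red_N(u_g))$.

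Suppose that $N$ splits, so that $\log(\red_N(u_g))=m_0C_g(\beta-\alpha)\log\varepsilon$. Substitute \eqref{eq:vartheta} into \eqref{eq:split}. The sum over $\Sigma$ contributes no constant term. Composition with $\varepsilon$ commutes with $\SL_2(\Z)$ and takes $\phi_{\fa,\lambda}$ to $\phi_{\fa,\lambda(\varepsilon\,\cdot)}$. So \eqref{eq:lambda} and Proposition \ref{prop:mu}(c) give
$$-2\alpha^{-1}\langle G,\fS\rangle\equiv\log\varepsilon\cdot\sum_\fa\ \sum_{\gamma\in\Gamma_0(Nd)\backslash\SL_2(\Z)}a_0\bigl(g|\gamma\cdot\mu_c(\phi_{\fa,\lambda_0}|\gamma)\bigr).$$
Sum first over $\Gamma_0(Nd)\backslash\Gamma_0(d)$, with representatives in $\Gamma(d)$. These affect only the component of $\phi_{\fa,\lambda_0}$ at $N$, which is $1_\fa-1_{\fa\fN}$. Locally at $N$, the lattice $\fa\fN$ has index $N$ in the self-dual lattices $\fa$ and $\fa\fN/\fN'$. By Lemma \ref{lem:trace}(a), the trace of $\phi_{\fa,\lambda_0}$ is therefore
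$$N\phi_\fa-(\beta/\alpha)\,\phi_{\fa\fN/\fN'}.$$
The double sum thus equals $(N-\beta/\alpha)C_g$. As $N\equiv1\pmod{p^t}$, we obtain
$$2\langle G,\fS\rangle=C_g\,(\beta-\alpha)\log\varepsilon,$$
as required.

Suppose finally that $N$ is inert. Then $\rho_g(\sigma_N)$ is antidiagonal and $\red_N(u_g)=0$, and it suffices to show that $G=0$. Let $V_\fb(N)$ be $V_\fb$ with its form multiplied by $N$. By \eqref{eq:gstar} and its analogue for $g$, the form $4g(z)g^*(Nz)$ is the sum of the images of the $\Gamma_0(Nd)$-invariant vectors
$$\overline{\phi}_\fa\otimes\phi_\fb\in\cS(V_\fa\oplus V_\fb(N))$$
under the equivariant maps $\phi_1\otimes\phi_2\mapsto\vartheta(\phi_1)\vartheta(\phi_2)$. The trace of such a vector to $\Gamma_0(N)$ is fixed by $\SL_2(\Z_\ell)$ for every $\ell\neq N$. Up to scaling, $V_\fa\oplus V_\fb(N)$ is the norm form of the quaternion algebra $(D,-N\cdot\Nm\fa/\Nm\fb)_\Q$. This algebra is split at infinity, and ramified at $N$ because $N$ is inert. It must therefore ramify at some other prime $\ell$, and Lemma \ref{lem:trace}(b) shows that the trace is zero. Hence $G=0$. \qed

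\end{document}
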